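\documentclass[12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{conj}[thm]{Conjecture}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{prob}[thm]{Problem}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\bH}{\mathbb{H}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fp}{\mathfrak{p}}
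\newcommand{\fC}{\mathfrak{C}}
\newcommand{\mult}{\operatorname{mult}}
\newcommand{\rk}{\operatorname{rk}}

\title[Nef cotangent bundles in positive characteristic]
{Abundance theorem for projective varieties with nef cotangent bundle in positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the abundance conjecture for smooth projective varieties with nef cotangent bundle over an algebraically closed field of characteristic $p>0$, in every dimension and for every $p$. The Iitaka fibration is equidimensional, and each of its fibers is the image of an abelian variety under a finite unramified morphism. The proof needs no lifting or ordinarity hypothesis, no resolution of singularities, and no minimal model program.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The classification of minimal varieties depends on the following conjecture.

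\begin{conj}[Abundance]
Let $X$ be a smooth projective variety over an algebraically closed field. If $K_X$ is nef, then some positive multiple of $K_X$ is base point free.
\end{conj}

Over $\mathbb{C}$, a proof appeared recently in \cite{Ope} and has been reworked in \cite{CP,HJL}. It relies on the minimal model program and on extending sections from a boundary divisor. Neither tool is available in general in characteristic $p$, where even a curve with torsion normal bundle on a surface need not move \cite{Tot}. In characteristic $p$ the conjecture is classical for surfaces, and it was proved for threefolds with $p>42$ in \cite{BWX}. In higher dimensions it remains open.

This paper concerns varieties whose cotangent bundle is nef. Following Wu--Zheng \cite{WZ} and H\"oring \cite{Hor}, Iwai and Matsumura \cite{IM} studied two questions about complex manifolds of this kind.
\begin{itemize}
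\item[(a)] Is the canonical bundle semi-ample?
\item[(b)] What is the structure of the Iitaka fibration?
\end{itemize}
They answered both when the numerical dimension $\nu(K_X)$ is at most one. For complex projective manifolds, the general case now follows from \cite{Ope} and \cite{Hor}. Our main results treat positive characteristic, with no restriction on $\dim X$, $\nu(K_X)$, or $p$.

\begin{thm}\label{main1}
Let $X$ be a smooth projective variety over an algebraically closed field of characteristic $p>0$. If $\Omega_X$ is nef, then $K_X$ is semi-ample.
\end{thm}

\begin{thm}\label{main2}
In the situation of Theorem \ref{main1}, let $f\colon X\to S$ be the Iitaka fibration. Then every fiber of $f$ is, as a set, the image of a finite unramified morphism from an abelian variety of dimension $\dim X-\nu(K_X)$.
\end{thm}

Over $\mathbb{C}$, the case $\nu(K_X)=0$ is a consequence of Yau's theorem. In characteristic $p$, it was obtained by Mehta--Srinivas \cite{MS} for ordinary varieties with trivial tangent bundle, and by Ejiri--Yoshikawa \cite{EY} for $F$-split varieties. Theorem \ref{main2} contains this case without such hypotheses.

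\begin{cor}\label{cor}
Let $X$ be as in Theorem \ref{main1}.
\begin{itemize}
\item[$(1)$] If $K_X\equiv0$, then $X$ has a finite \'etale cover by an abelian variety.
\item[$(2)$] If $X$ is not covered by images of positive-dimensional abelian varieties under finite morphisms, then $K_X$ is ample.
\end{itemize}
\end{cor}

Both theorems are deduced from an existence theorem for abelian varieties.

\begin{thm}\label{main3}
Let $X$ be a smooth projective variety without rational curves, over an uncountable algebraically closed field of characteristic $p>0$. Let $N_X$ be a nef line bundle which is not big, and assume that $\Omega_X\otimes N_X$ and $T_X\otimes N_X$ are nef. Let $\Sigma\subset X$ be a countable union of proper closed subsets. Then there is a nonconstant morphism $v\colon A\to X$ from an abelian variety such that $v^*N_X\equiv0$ and $v(A)\not\subset\Sigma$.
\end{thm}

The proof of Theorem \ref{main3} does not extend sections from a divisor. Instead, we trivialize Frobenius direct images of the structure sheaf. This gives varieties with free actions of large commutative infinitesimal group schemes. Such an action forces a fibration on the square of the variety, and this fibration yields a nontrivial Albanese map. We then show that the variety is dominated by a semi-abelian variety.

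Several ingredients adapt earlier ideas. Proposition \ref{two} is a version, for finite torsors, of the Frobenius determinant argument on $X\times X$ in \cite[Sections 8--9]{Ope}. Steps 1--3 of Proposition \ref{gap} follow the characteristic zero theory of Seshadri constants at very general points \cite{EKL,Nak,HK,AI}, with a degree estimate modeled on \cite[Lemma 5.4]{HJL}. The use of frame bundles is inspired by Nori's fundamental group scheme \cite{Nor}. The only results we use without proof are published ones.

Section \ref{sec2} introduces the class of varieties in which the argument takes place. Section \ref{sec3} deduces Theorems \ref{main1} and \ref{main2} from Theorem \ref{main3}. Section \ref{sec4} contains two estimates for Seshadri constants, and Section \ref{sec5} proves Theorem \ref{main3}. The appendix contains a lemma on group schemes and two open problems.

\section{Preliminaries}\label{sec2}

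\subsection{Notation}

The ground field $k$ is algebraically closed of characteristic $p>0$. By spreading out and specializing, Theorems \ref{main1} and \ref{main2} may be checked after extending $k$, so we assume that $k$ is uncountable. We write $F$ for the absolute Frobenius, $q=p^e$, and $\cP^j$ for the bundle of $j$-jets. Line bundles are often written additively, $E\langle D\rangle$ is a $\Q$-twisted bundle, and $D\preceq D'$ means that $D'-D$ is pseudoeffective. On a product, the subscripts $1,2$ denote pull-backs from the factors, and $\Delta$ is the diagonal.

For a nef and big $\Q$-divisor $L$ on a $d$-fold, $\varepsilon(L)$ is the Seshadri constant at a very general point $x$. We let $\tau(L)$ be the supremum of $\mult_xD$ over effective $D\sim_\Q L$. Intersecting on the blow-up of $x$ gives
\begin{equation}\label{sesh}
\tau(L)\,\varepsilon(L)^{d-1}\le L^d\le\tau(L)^d,\qquad L^{r}\cdot V\ge\varepsilon(L)^r
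\end{equation}
for every $r$-dimensional subvariety $V\ni x$.

We use the following standard facts.
\begin{itemize}
\item Nefness of bundles is preserved by extensions, tensor products, and polynomial functors. For the last two, note that if $E$ is nef on a smooth curve, then all $F^{e*}E$ become globally generated after one fixed twist.
\item A line bundle receiving a nonzero map from a nef bundle is pseudoeffective.
\item A map between numerically flat bundles has constant rank, and its kernel and cokernel are numerically flat \cite{Lan1}.
\item A rational map from a regular excellent $k$-scheme to a projective variety without rational curves is a morphism \cite[VI.1]{Kol}.
\end{itemize}

\subsection{Bounded vector bundles}

\begin{defn}
A \emph{triple} $(Y,U,N)$ consists of a normal projective variety $Y$, a smooth dense open subset $U$, and a nef line bundle $N$, subject to the following condition: $Y\setminus U$ is the support of an effective Cartier divisor $\partial$ such that $cN\pm\partial$ are nef for some $c>0$. Its \emph{defect} is $\dim Y-\nu(N)$.

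A vector bundle $E$ on $U$ is \emph{bounded} if some $F^{e*}E$ extends to a bundle $\bar E$, on a modification of $Y$ which is an isomorphism over $U$, such that $\bar E\langle cN\rangle$ and $\bar E^*\langle cN\rangle$ are nef for some $c$. The triple is \emph{bounded} if $\Omega_U$ is bounded.

An \emph{enlargement} is a triple $(Y',U',N')$ with a birational morphism $Y'\to Y$ that identifies $U'$ with an open subset of $U$, such that $N'-N$ is nef. It is a \emph{refinement} if moreover $N'\preceq cN$ for some $c$.
\end{defn}

Bounded bundles stay bounded under enlargements, and products of bounded triples are bounded. We freely replace $Y$ by normal modifications which are isomorphisms over $U$. A line bundle $D$ on $U$ is called \emph{$N$-big} if $\bar D+cN$ is big for $c\gg0$, where $\bar D$ is an extension of $D$. This does not depend on the extension, and it is unchanged by refinements.

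\begin{lem}\label{abel}
Let $(Y,U,N)$ be a triple.
\begin{itemize}
\item[$(1)$] Bounded bundles are closed under duals, tensor products, polynomial functors, and extensions over $U$.
\item[$(2)$] After a refinement, a given map $E\to E'$ of bounded bundles has constant rank, and its kernel, image, and cokernel are bounded.
\end{itemize}
\end{lem}

\begin{proof}
The inclusion $U\to Y$ is affine. Hence sections and extension classes defined over $U$ extend to $Y$ after twisting by a multiple of $\partial$. This proves (1), and in (2) it lets us assume that a Frobenius pull-back of the map extends to $\bar E\to\bar E'$.

Let $r$ be the generic rank. Blow up the image of $\bigwedge^r\bar E\otimes\bigwedge^r\bar E'^*\to\cO_Y$, so that this ideal becomes $\cO(-\partial')$. Then $cN-\partial'$ is nef for some $c$. Removing $\partial'$ from $U$ and replacing $N$ by $(c+1)N-\partial'$ is a refinement.

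The kernel and the saturated image are now subbundles. If $G$ is the image, then $\det G$ is a quotient of $\bigwedge^r\bar E$, and $-\det G-\partial'$ is a quotient of $\bigwedge^r\bar E'^*$. So the kernel, image, and cokernel have bounded determinants. Each of them, or its dual, is a quotient of $\bar E$, $\bar E^*$, or $\bar E'$. We conclude by the identity $G^*=\bigwedge^{\rk G-1}G\otimes\det G^{-1}$, applied to each of them.
\end{proof}

\begin{lem}\label{nef}
Let $(Y,U,N)$ be a bounded triple, and let $D$ be a line bundle on $U$ which receives a nonzero map from a bounded bundle $E$. Then $D$ extends to a $\Q$-line bundle $\bar D$ such that $\bar D+cN$ is nef for some $c$.
\end{lem}

\begin{proof}
For $j\gg0$, the $j$-jet of the given section of $E^*\otimes D$ vanishes nowhere on $U$. The bundle $\cP^j(E^*\otimes D)\otimes D^{-1}$ is an iterated extension of the bundles $S^i\Omega_U\otimes E^*$, so it is bounded. Thus $D$ is a quotient of a bounded bundle. After a Frobenius pull-back, this quotient extends to a modification of $Y$.
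\end{proof}

In this situation we may replace $N$ by a multiple $N'$ of $\bar D+(c+1)N$, which makes $D$ bounded. We call this the \emph{enlargement by $D$}. It applies to every effective divisor on $U$.

Put $\nu=\nu(N)$ and let $\delta$ be the defect. Since $cN-\partial$ is nef, $N^\nu$ is numerically zero on every component of $\partial$. Therefore, for line bundles $D_i$ on $U$,
\begin{equation}\label{int}
D_1\cdots D_\delta\cdot N^\nu\ \text{ is an integer independent of the extensions to }Y.
\end{equation}
It vanishes if one of the $D_i$ is bounded.

\begin{lem}\label{vert}
Suppose that the triple is bounded and $\delta>0$. Let $D$ be an effective divisor on $U$, let $N'$ be the enlargement by $D$, and let $H$ be a nef class with $H+N$ big. Then $\nu(N')=\nu$ if and only if $D\cdot H^{\delta-1}\cdot N^\nu=0$. In this case we call $D$ \emph{vertical}.
\end{lem}

\begin{proof}
The number in question is a positive multiple of $N'\cdot(H+N)^{\delta-1}\cdot N^\nu$. Its vanishing does not depend on the nef and big class $H+N$, so we may take $H$ very ample and cut down to $\delta=1$. Then $N'\cdot N^\nu>0$ if and only if $N'$ is big.
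\end{proof}

\begin{lem}\label{quot}
Let $(Y,U,N)$ be a bounded triple, and let a finite infinitesimal group scheme $\bH$ act freely on $U$. After a refinement, $U/\bH$ is the open part of a bounded triple $(Y',U/\bH,N')$, where $\pi\colon Y\to Y'$ is a finite homeomorphism and $\pi^*N'$ is a multiple of $N$.
\end{lem}

\begin{proof}
A power of Frobenius factors as $Y\xrightarrow{\pi}Y'\xrightarrow{\pi'}Y$, where $Y'$ is normal with function field $k(U/\bH)$. Put $N'=\pi'^*N$. It is enough to show that $\pi^*\Omega_{U/\bH}$ is bounded.

This bundle is $J/JI$, where $I$ and $J$ are the ideals of $\Delta$ and of $U\times\bH$ in $U\times U$. For $j\gg0$, the sheaf $J/I^{j+1}$ is the kernel of $\cP^j_U\to\cO_U\otimes\cO(\bH)$, and $JI/I^{j+1}$ is the image of a multiplication map. Lemma \ref{abel} applies.
\end{proof}

\subsection{Jets along the boundary}

\begin{lem}\label{jet}
Let $(Y,U,N)$ be a bounded triple of dimension $d$. After modifying $Y$, there are a power $\phi$ of Frobenius and a sheaf of $\cO_Y$-algebras $\Lambda$ extending $\phi^*\cP_U^\infty$ with the following properties.
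\begin{itemize}
\item Locally $\Lambda=\cO_Y[[v_1,\dots,v_d]]$, with augmentation ideal $\Lambda_+=(v_1,\dots,v_d)$.
\item $\Lambda$ contains the Taylor series of every local function on $Y$.
\item The bundle $\cE=\Lambda_+/\Lambda_+^2$ has $\cE^*\langle cN\rangle$ nef for some $c$.
\end{itemize}
\end{lem}

\begin{proof}
Let $\bar E$ be an extension of $\phi^*\Omega_U$ as in the definition of boundedness. Work on an affine chart where $\bar E$ is free and $\partial=\{t=0\}$. Let $u_1,u_2,\dots$ be the Taylor series, without constant terms, of finitely many generators of the coordinate ring. Choose $\cO[1/t]$-linear combinations $e_1,\dots,e_d$ of the $u_j$ which lift a basis of $\bar E$. Then
\[
u_j=\sum_ib_{ji}e_i+Q_j(u),
\]
where $b_{ji}\in\cO[1/t]$, and $Q_j$ is a polynomial over $\cO[1/t]$ with no terms of degree less than two.

By iterating this relation, we see that the coefficient of $e^\alpha$ in $u_j$ has a pole of order $O(|\alpha|)$. The same bound holds for the changes of the coordinates $e_i$ between finitely many charts, and their linear parts are regular and invertible. So we can take $v_i=e_i/t^{c'}$ for $c'\gg0$. Then $\cE=\bar E(c'\partial)$.
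\end{proof}

For a line bundle $\cM$ on $Y$, let $\Lambda(\cM)$ be its tensor product with $\Lambda$ along the Taylor map. Sections of $\cM$ have Taylor series in $\Lambda(\cM)$, and the graded pieces of $\Lambda(\cM)$ are $S^j\cE\otimes\phi^*\cM$.

\begin{defn}
An ample $\Q$-divisor $L$ on $Y$ is \emph{admissible} if $L-N$ and $\cE^*\langle\phi^*L\rangle$ are nef, for some $\Lambda$ as in Lemma \ref{jet}.
\end{defn}

For $c\gg0$, the sum of $cN$ and any ample $\Q$-divisor is admissible. If $L$ is admissible, then so is $L_1+L_2$ on $Y\times Y$. Moreover, the map $\phi^*\Omega_Y\to\cE$ shows that $(d+1)L-K_Y$ is $\Q$-effective, and that $T_Y\langle L\rangle$ is nef on complete curves in $Y_{\rm reg}$ which meet $U$.

\begin{lem}\label{count}
Let $L$ be an ample $\Q$-divisor on a normal projective $d$-fold $Y$. Let $C\subset Y_{\rm reg}$ be a general complete intersection curve for a very ample multiple $lL$. For $t\gg0$, every vector bundle $G$ on $Y_{\rm reg}$ with $G^*\langle tL\rangle|_C$ nef satisfies
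\[
h^0(G)\le2\,(\rk G)\,t^dL^d .
\]
\end{lem}

\begin{proof}
Filtering by the order of vanishing along $C$ gives
\[
h^0(G)\le\sum_{\alpha\in\mathbb{N}^{d-1}}h^0\bigl(C,G(-|\alpha|lL)\bigr).
\]
Line subbundles of $G|_C$ have degree at most $tL\cdot C$. Hence each term is at most $(\rk G)(tl^{d-1}L^d+1)$, and it vanishes if $|\alpha|l>t$.
\end{proof}

\section{Abundance and the Structure of the Iitaka Fibration}\label{sec3}

In this section we assume Theorem \ref{main3} and prove Theorems \ref{main1} and \ref{main2}. Let $X$ be a smooth projective $n$-fold with $\Omega_X$ nef, and let $H$ be very ample. Then $X$ has no rational curves, and $T_X\otimes K_X$ is nef.

We call a morphism $u\colon A\to X$ from an abelian variety \emph{null} if $u^*K_X\equiv0$. In this case $u^*T_X$ is numerically flat, so
\begin{equation}\label{rigid}
\text{a section of $u^*T_X$ which vanishes at one point is zero.}
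\end{equation}
Finite null morphisms form countably many families. Let $g\ge0$ be the largest value of $\dim A$ in a family which dominates $X$. This number does not change when $X$ is replaced by a finite \'etale cover.

\subsection{The maximal family of abelian varieties}

\begin{lem}\label{family}
There are an abelian scheme $\pi\colon\cA\to B$ of relative dimension $g$ over a smooth projective variety and a generically finite surjection $u\colon\cA\to X$ which is finite and null on every fiber $A_b$. Moreover, $u^*K_X=\pi^*M$ for a line bundle $M$ on $B$.
\end{lem}

\begin{proof}
Cut the base of a dominant family down to dimension $n-g$. By Gabber's lemma \cite{Del} and de Jong's theorem \cite{dJ}, after an alteration the family extends to a semi-abelian scheme over a smooth projective base $B$.

We claim that all fibers are abelian. This can be tested over a discrete valuation ring $R$ whose generic point lies in the original family. Normalize $X_R$ in the generic fiber. By the reduced fiber theorem \cite{BLR}, we may assume that this model is smooth over $R$ at the generic points of its special fiber. It then maps to the N\'eron model near these points. A component of the special fiber is finite over $X$, so it is not ruled. By Abhyankar's lemma \cite[VI.1.2]{Kol}, it is birational to a component of the special fiber of the N\'eron model. Hence the latter has no toric part.

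Thus $\cA$ is an abelian scheme, and $u$ extends to $\cA$ because $X$ has no rational curves. On each fiber, $u^*H$ is nef and big, hence ample, and $u^*K_X$ is numerically trivial.

Let $A$ be a general fiber. The bundle $\Omega_\cA|_A$ is unipotent, that is, an iterated extension of trivial bundles. Hence so is $\cP^j_\cA|_A$. The map $u^*\cP^j_X|_A\to\cP^j_\cA|_A$ is a map of numerically flat bundles. At a general point, $u$ induces an injection of completed local rings. By Chevalley's lemma, for $j\gg0$ the kernel of our map therefore has zero image in $u^*\cP^1_X|_A$. So $u^*\Omega_X|_A$ is a numerically flat subquotient of a unipotent bundle, and it is unipotent. Its determinant is trivial, and the seesaw theorem gives $M$.
\end{proof}

\begin{lem}\label{fibration}
After replacing $X$ by a finite \'etale cover through which $u$ factors, there is a morphism $f\colon X\to S$ onto a normal projective variety, with $f_*\cO_X=\cO_S$, whose fibers are the sets $u(A_b)$. The class $\pi^*\pi_*(u^*H^{g+1})$ is numerically the pull-back of an ample $\Q$-divisor on $S$.
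\end{lem}

\begin{proof}
The Chow forms of the cycles $u_*[A_b]$ define a morphism $h\colon B\to\mathbb{P}^m$ with $h^*\cO(1)\equiv\pi_*(u^*H^{g+1})$; see \cite[Chapter 5]{MFK}. Let $\Gamma\subset\mathbb{P}^m\times X$ be the image of $\cA$.

We first show that $\Gamma\to X$ is finite. Otherwise there are a curve $C\to B$, on which $h$ is nonconstant, and a section of $\cA_C$ which is contracted by $u$. Take this section as the origin. Then $u^*H$ is trivial on the zero section, so it has degree zero on every torsion multisection. These curves are dense in $\cA_C$, and they are all contracted. Hence $\dim u(\cA_C)=g$ and $h$ is constant on $C$, a contradiction.

Next, consider two $k[[t]]$-points of $\cA$ with the same closed point and the same image in $X$. Taking them as origins, we obtain abelian schemes $u_i\colon\cA_i\to X$ over $k[[t]]$, for $i=1,2$. We claim that they have the same image in $X_{k[[t]]}$. Modulo $t^j$, some multiplication map $[p^l]$ on the common special fiber lifts to an isogeny $\psi\colon\cA_1\to\cA_2$, by Drinfeld's lemma \cite[Lemma 1.1.3]{Kat}. The maps $u_2\circ\psi$ and $u_1\circ[p^l]$ agree on the special fiber and on the origin. By \eqref{rigid}, applied order by order, they are equal. Isogenies are faithfully flat, so $u_1$ and $u_2$ satisfy the same homogeneous equations modulo $t^j$. As $j$ is arbitrary, the claim follows.

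Let $X'$ be the normalization of $X$ in the separable closure of $k(X)$ in $k(\Gamma)$. Let $X''$ be the normalization of $X$ in a normal closure of $k(\cA)$. Suppose that $X'\to X$ is not \'etale. By purity, some automorphism $\gamma$ of $X''$ over $X$ fixes a prime divisor pointwise and is not the identity on $k(X')$. Take a general arc through a general point of this divisor. This arc and its translate by $\gamma$ give two $k[[t]]$-points of $\cA$ as above, with different images in $\Gamma$. This contradicts the claim, so $X'\to X$ is \'etale.

A general point of $X'$ determines one subvariety $u(A_b)\subset X$ and a smooth point on it. Therefore, after replacing $X$ by $X'$, the finite morphism $\Gamma\to X$ is generically injective. It is then purely inseparable, and a power of Frobenius composed with $\Gamma\to\mathbb{P}^m$ descends to $X$. We take $f$ to be its Stein factorization.
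\end{proof}

\subsection{Proof of the main results}

\begin{lem}\label{big}
The nef line bundle $M$ is big.
\end{lem}

\begin{proof}
After a further alteration of $B$ and a change of origin, we may assume that $u^*H$ is symmetric on the fibers. Write $u^*H=\hat H+\pi^*H_0$, where $\hat H$ is trivial on the zero section. Then $[m]^*\hat H=m^2\hat H$. It follows that $\hat H=\lim m^{-2}[m]^*u^*H$ is nef, and that $\pi_*(\hat H^j)\equiv0$ for $j\ne g$. In particular, $\pi_*(u^*H^{g+1})$ is a positive multiple of $H_0$. By Lemma \ref{fibration}, $\hat H\equiv u^*H'$ for a nef $\Q$-divisor $H'$ on $X$.

Suppose that $M$ is not big. Then
\[
\bigl(u^*(K_X+H')\bigr)^n=\tbinom ng\,(\pi^*M)^{n-g}\cdot\hat H^g=0 .
\]
We apply Theorem \ref{main3} to a multiple of $K_X+H'$. We choose $\Sigma$ to contain the images of all finite null morphisms with $\dim A>g$, and the images of all points of $\cA$ whose multiples are not dense in their fiber. This is possible because abelian subvarieties are rigid. We obtain a nonconstant null morphism $v\colon A'\to X$ with $v^*H'\equiv0$ and $v(A')\not\subset\Sigma$. Since $H'$ is $f$-ample, $f\circ v$ is nonconstant.

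Choose a generically finite cover $T\to A'$, with $T$ normal and projective, on which $v$ lifts to a section $P$ of $\cA_T$. This section has canonical height zero. By the Lang--N\'eron theorem \cite[Theorem 9.15]{Con}, a multiple of $P$ lies in the image of the $k(T)/k$-trace $\iota\colon(A_0)_{k(T)}\to\cA_{k(T)}$. The multiples of $P$ are dense, so $\iota$ is surjective. For general $t\in T$, the map $z\mapsto u(P(t)+\iota_t(z))$ is thus a null morphism from $A_0$ onto a fiber of $f$.

Let $\mathcal{H}$ be the connected component of ${\rm Hom}(A_0,X)$ containing these morphisms. It is proper because $X$ has no rational curves. By \eqref{rigid}, evaluation at the origin $\mathcal{H}\to X$ is unramified. Let $A''$ be the closure of the image of $T$ in $\mathcal{H}\times_XA'$. It is finite, unramified, and surjective over $A'$. So it is \'etale over $A'$, and it is an abelian variety.

The induced morphism $A_0\times A''\to X$ is null, since $K_X$ is nef and numerically trivial on both factors. Its image has dimension greater than $g$ and is not contained in $\Sigma$. It factors through a finite null morphism from a quotient abelian variety, which contradicts the choice of $\Sigma$.
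\end{proof}

\begin{proof}[Proof of Theorems \ref{main1} and \ref{main2}]
Both assertions descend from finite \'etale covers, so we may assume that $f\colon X\to S$ is as in Lemma \ref{fibration}. Pushing forward $u^*K_X=\pi^*M$ shows that $K_X$ is $\Q$-linearly equivalent to a divisor which does not dominate $S$. The fibers of $f$ are irreducible and of constant dimension. Hence $K_X\sim_\Q f^*D$ for a Weil $\Q$-divisor $D$ on $S$.

The intersection of $g$ general hypersurfaces of large degree is finite over $S$, and the pull-back of $D$ to it is $\Q$-Cartier. Taking norms, we see that $D$ is $\Q$-Cartier.

Let $H_S$ be ample on $S$. By Lemma \ref{big}, $cK_X-f^*H_S$ is $\Q$-effective for $c\gg0$. By Lemma \ref{nef} for the triple $(X,X,K_X)$, it is nef for still larger $c$. Therefore $D$ is ample. So $K_X$ is semi-ample, and $f$ is the Iitaka fibration.

Finally, let $u\colon A\to X$ be a finite null morphism onto a fiber. The kernel of $T_A\to u^*T_X$ is numerically flat, so it is a constant restricted Lie subalgebra. If it is nonzero, then $u$ factors through the corresponding quotient of $A$, and the degree drops. After finitely many steps, $u$ is unramified.
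\end{proof}

Corollary \ref{cor} consists of the cases $\dim S=0$ and $\dim S=n$.

\section{On Seshadri Constants of Bounded Triples}\label{sec4}

We consider sequences of objects of a fixed dimension and suppress the index. The symbol $O(\cdot)$ refers to bounds independent of this index.

\subsection{Small Seshadri constants give fibrations}

\begin{prop}\label{gap}
Consider a sequence of bounded triples $(Y,U,N)$ of dimension $d$ with admissible divisors $L$. Put $a=\varepsilon(L)$, and assume that $a\to0$ and $a^d/L^d\to0$. After passing to a subsequence, there is a dominant rational map $Y\dashrightarrow B$ such that:
\begin{itemize}
\item[$(1)$] its very general reduced fiber $V$ is irreducible of dimension $r$, with $0<r<d$ and $L^r\cdot V=O(a^r)$;
\item[$(2)$] no function in $k(B)$ has an $N$-big polar divisor on $U$.
\end{itemize}
\end{prop}

\begin{proof}
Put $\cL=L_1+L_2$. In this proof, $\Lambda$ and $\cE$ refer to $Y\times Y$. Let $|\cL|_s$ be the set of effective $\Q$-divisors which are $\Q$-linearly equivalent to $\cL$ and have multiplicity at least $s$ along $\Delta$. Let $\cB_s\subset U\times U$ be their common zero set.

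\smallskip
\emph{Step 1: for $s\le1$, every member of $|\cL|_s$ has multiplicity at least $s/2$ at every point of $\cB_{s/4}$.}

Suppose that $\sigma\in H^0(m\cL)$ has order at least $ms$ along $\Delta$, and order $j<ms/2$ at a point $z\in U\times U$. Its Taylor series in $\Lambda(m\cL)/\Lambda_+^{j+1}$ has a zero ideal $\fa$. This ideal is trivial at $z$. It has order at least $q_0ms/2$ along $\Delta$, where $\phi$ is the $q_0$-th power map.

The ideal $\fa$ is a quotient of a bundle which is nef after twisting by $q_0(m+j)\cL$. So $2q_0m\cL-E$ is ample on the blow-up of $\fa$, where $E$ is the exceptional divisor. This gives a member of $|\cL|_{s/4}$ which misses $z$.

\smallskip
\emph{Step 2: a component $R$ of small degree.}

For $s\le1$, apply Lemma \ref{count} to $S^j\Omega_Y\otimes\cO(2mL)$ with $j<sm$. We find that vanishing to order $sm$ along $\Delta$ imposes at most
\begin{equation}\label{cond}
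O(s^dL^d)\,m^{2d}
\end{equation}
conditions on $H^0(m\cL)$ for $m\gg0$. Hence $\cB_s\ne U\times U$ when $s=O(a)$. On the other hand, through a very general point $x$ there is a curve $C$ with $L\cdot C<2a\mult_xC$, and the part of $\{x\}\times C$ in $U\times U$ lies in $\cB_{2a}$.

Let $d+r(s)$ be the largest dimension of a component of $\cB_s$ containing $\Delta$. The function $r(s)$ is nondecreasing. By a diagonal argument, we find a subsequence and rational numbers $2a\le s=O(a)$ and $b\le1$ such that
\[
b/a\to\infty,\qquad r(s)=r(b)=:r,\qquad 0<r<d .
\]
Choose a component $R\supset\Delta$ of $\cB_s$ of dimension $d+r$. It is also a component of $\cB_b$. Put $c=d-r$, the codimension of $R$.

By Step 1, the members of $|\cL|_{4s}$ have multiplicity at least $2s$ along $R$. Let $P_m$ be $1/m$ times the moving part of the corresponding subsystem of $|m\cL|$. Cutting by $d+r$ general hypersurfaces and using the refined B\'ezout theorem \cite[\S12.2]{Ful}, we obtain
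\[
P_m^{2d}\le P_m^c\cdot\cL^{d+r}\le\cL^{2d}-(2s)^c\,\cL^{d+r}\cdot\bar R .
\]
By \eqref{cond} and Fujita approximation for graded linear series \cite{KK}, we have $\sup_mP_m^{2d}\ge\cL^{2d}-O(s^dL^d)$. Thus $\cL^{d+r}\cdot\bar R=O(a^r)L^d$. Consequently, for very general $x$, every component $V$ of the fiber $\bar R_x$ satisfies $L^r\cdot V=O(a^r)$.

\smallskip
\emph{Step 3: $R$ defines a fibration.}

The components of the geometric generic fiber of $R\to U$ are conjugate, and $\Delta$ is a section. So each component $V$ of $\bar R_x$ contains $x$. On the blow-up of $x$, take complete intersection curves in the strict transform of $V$ for an ample class close to $L-\frac a2E_x$. We see that $V$ is generically covered by curves $C$ with
\begin{equation}\label{short}
L\cdot C=O(a)\mult_xC .
\end{equation}

Let $(x,y)\in R$ be very general, with $y\in V$, and let $V'$ be a component of $\bar R_y$. Every member of $|\cL|_b$ has multiplicity at least $b/2$ at $(x,y)$. By \eqref{short} for $V'$ and $y$, it contains $\{x\}\times V'$. As $(x,y)$ varies, these sets sweep out an irreducible subset of $\cB_b$ which contains $R$, and hence equals $R$. Therefore $V'=V$.

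So $\bar R_x=V$ is irreducible, and $\bar R_y=V$ for general $y\in V$. The Chow point of $\bar R_x$ defines the required map $Y\dashrightarrow B$. This proves (1). Note that $h(x)=h(y)$ on $R$ for all $h\in k(B)$.

\smallskip
\emph{Step 4: a bound for the conormal sheaf.}

Let $\cC\subset\Omega_U=I_\Delta/I_\Delta^2$ be the image of the ideal $I_R$, and put $D=-\det\cC$. We show that $\cC$ has rank $c$ and that
\begin{equation}\label{conormal}
\bar D\preceq O(1/b)\,L+\mu N
\end{equation}
for some $\mu$, which may depend on the index.

Let $\fp$ be the maximal ideal at the generic point of $R$. Let $\fa$ be the base ideal of the sections of $m\cL$ of order at least $bm$ along $\Delta$, for one sufficiently divisible $m$. At the generic point of $R$, the ideal $\fa$ is $\fp$-primary and is contained in $\fp^{bm/2}$.

For $q=p^e\gg0$, choose $l$ maximal with $\fa^l\not\subset\fp^{[q]}$, and then $i$ maximal with $\fa^l\fp^i\not\subset\fp^{[q]}$. Then $lm\le2cq/b$, and $i$ is bounded independently of $q$. Hence $\fa^lI_R^{i+1}\otimes\cM$ is generated on $U\times U$ by global sections $\sigma_1,\sigma_2,\dots$ of a line bundle $\cM=O(q/b)\cL$. These sections lie in $I_R^{[q]}$ on $U\times U$, because Frobenius is flat there and so $I_R^{[q]}$ is primary.

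Along $\bar R$, the Taylor series of $\sigma_j$ therefore has a class in
\[
\Lambda_+^{[q]}\Lambda(\cM)\big/(\Lambda_+^2)^{[q]}\Lambda(\cM)\;=\;F^{e*}\cE\otimes\bigl(\Lambda(\cM)/\Lambda_+^{[q]}\bigr).
\]
Together these classes give a map $\psi\colon\cG\to F^{e*}\cE$ of bundles on $\bar R$. Here $\cG$ is a sum of copies of $(\Lambda(\cM)/\Lambda_+^{[q]})^*$, so $\cG\langle O(q/b)\phi^*\cL\rangle$ is nef.

We describe $\psi$ on $R$. If locally $\sigma_j=\sum_\lambda h_\lambda^qs_\lambda$ with $h_\lambda\in I_R$, then the class of $\sigma_j$ is the pull-back by $\phi F^e$ of
\[
\sum_\lambda dh_\lambda\otimes s_\lambda\ \in\ \bigl(\Omega_{U\times U}\otimes F^e_*\cM\bigr)|_R .
\]
Thus $\psi|_R$ is the pull-back by $\phi F^e$ of a map with values in $dI_R$. It has generic rank $c$: indeed, $\fa^l\fp^{i+1}$ contains $h^qs_0$ for all $h\in\fp$ and some $s_0\notin\fp^{[q]}$.

Suppose that $\bigwedge^c\psi$ vanishes on $\Delta$. Being a Frobenius pull-back, it then vanishes there to order at least $q_0q$. Restrict it to $\{x\}\times C$ for a general curve $C$ as in \eqref{short}. The nefness bounds for $\cG$ and $\cE^*$ give
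\[
q_0q\mult_xC\le O(q_0q/b)\,L\cdot C=O(a/b)\,q_0q\mult_xC,
\]
which is absurd. So $\bigwedge^c\psi$ is nonzero on $\Delta$. Hence $\cC$ has rank $c$, and on $U=\Delta$ we have a nonzero map $\bigwedge^c\cG\to\cO(-q_0qD)$. It extends to $Y$ after twisting by a multiple of $\partial$. This proves \eqref{conormal}.

\smallskip
\emph{Step 5: the enlargement $N'$ by $D$ is not big on $V$.}

The inclusion $\cC\subset\Omega_U$ gives a nonzero map $\bigwedge^cT_U\to D$. By Lemma \ref{nef}, we may assume that $\bar D+\mu N$ is nef, and the enlargement $N'$ is defined. Let $j=r-\nu(N|_V)$. The argument for \eqref{int} applies on $V$, and shows that $(\bar D+\mu N)^j\cdot N^{r-j}\cdot V$ is a nonnegative integer. By \eqref{conormal}, and because $L-N$ is nef, this integer is at most
\[
O(b^{-j})\,L^j\cdot N^{r-j}\cdot V=O\bigl((a/b)^r\bigr).
\]
So it is eventually zero. Then $N'^j\cdot N^{r-j}\cdot V=0$, and $N'|_V$ is not big.

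\smallskip
\emph{Step 6: conclusion.}

By Lemma \ref{abel}, we may refine the enlarged triple so that $\det\cC\to\bigwedge^c\Omega_U$ has no zeros on its open part $U'$. Away from a subset of codimension two in $U'$, the sheaf $\cC$ is then a subbundle of rank $c$, and $R\to U$ is smooth along $\Delta$.

Near any point of $U'$, choose functions $z_1,\dots,z_r$ whose differentials form a basis of $\Omega/\cC^{\rm sat}$. Away from codimension two, the completion of $R$ along $\Delta$ has coordinates $\zeta_i=z_i(y)-z_i(x)$. The second projection gives a ring homomorphism
\[
\theta\colon\cO\to\cO[[\zeta_1,\dots,\zeta_r]],\qquad\theta(z_i)=z_i+\zeta_i .
\]
By normality, $\theta$ extends across the subset of codimension two. It fixes $k(B)$, and it preserves the ideal of a very general fiber $V$.

For $y\in V\cap U'$, evaluating the coefficients at $y$ gives a homomorphism $\theta_y\colon\cO_{V,y}\to k[[\zeta]]$. It is surjective on completions, so it is injective because $\dim V=r$. Write a function $h\in k(B)$ near $y$ as $h'/h''$ with $h',h''$ coprime. From $\theta(h)=h$ we get that $h''$ divides $\theta(h'')$. If $h''(y)=0$, then $\theta_y(h'')=0$, so $h''$ vanishes on $V$. This is impossible for general $V$.

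Thus the polar divisor $\Theta$ of $h$ misses $V\cap U'$. It follows that $\bar\Theta|_V$ is dominated by a multiple of $N'|_V$, which is not big. Hence $\Theta$ is not $N$-big.
\end{proof}

\subsection{Covers which are trivial along the diagonal}

\begin{prop}\label{two}
There is a constant $C=C(d)$ with the following property. Let $(Y,U,N)$ be a bounded triple of dimension $d$, and let $L$ be admissible with $\tau(L)<1/C$. Let $\pi\colon Z\to Y\times Y$ be a finite surjection from a normal variety such that $\cA=\pi_*\cO_Z$ is locally free on $U\times U$. Suppose that there is an effective Cartier divisor $G$ on $Y$, with $L-G$ nef, such that:
\begin{itemize}
\item $\cA|_\Delta(G)$ is generically generated by global sections;
\item $\det\cA+G_1+G_2$ is $\Q$-effective.
\end{itemize}
Then $\varepsilon(\pi^*(L_1+L_2))\le C\tau(L)$.
\end{prop}

\begin{proof}
Put $\cL=L_1+L_2$, $\tau=\tau(L)$, and $\rho=\rk\cA$. Here $O(\cdot)$ depends only on $d$. If the assertion fails, choose $\beta$ with $C\tau<\beta<\min\{1,\varepsilon(\pi^*\cL)\}$. For $q=p^e\gg0$, take a sufficiently divisible $m$ close to $2dq/\beta$, and put $R=q^{2d}$.

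The sections of $m\pi^*\cL$ generate $\cO_Z/\fm_z^{[q]}$ at a general point $z$. So we can choose $R$ of them, say $s_1,\dots,s_R$, such that
\[
\Psi\colon\cA^{\oplus R}\to F^e_*\bigl(\cA(m\cL)\bigr),\qquad(h_i)\mapsto\sum h_i^qs_i ,
\]
is generically an isomorphism of sheaves of rank $\rho R$.

We bound the rank of $\Psi$ at the generic point of $\Delta$. After twisting by $G$, the image of $\Psi|_\Delta$ is generically spanned by global sections. Choose, independently of $q$, a map $\cA\to\cO(m_0\cL)^{\oplus\rho}$ which is an isomorphism at that point. Put $\cM=\cO_Y((m+m_0)L)$. Then the rank is at most
\[
\rho\,h^0\bigl(Y_{\rm reg},F^e_*\cM\otimes F^e_*\cM\otimes\cO(G)\bigr)
=\rho\,h^0\bigl(Y_{\rm reg},F^{e*}F^e_*\cM\otimes\cM(qG)\bigr).
\]
The bundle $F^{e*}F^e_*\cM$ has rank $q^d$. It is filtered by the tensor products of $\cM$ with truncated symmetric powers of $\Omega_Y$ of degree at most $dq$. By Lemma \ref{count} and \eqref{sesh}, the rank is at most
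\[
\rho\,q^d\,O(m^dL^d)=\rho R\cdot O\bigl((\tau/\beta)^d\bigr).
\]
This is at most $\rho R/2$ if $C$ is large. Hence $\det\Psi$ has multiplicity at least $\rho R/2$ along $\Delta$.

On the other hand, the divisor of $\det\Psi$ is $\Q$-linearly equivalent to
\[
\frac Rq\Bigl(\det\cA+\rho m\cL+\rho\,\frac{q-1}2K_{Y\times Y}\Bigr)-R\det\cA .
\]
After adding an effective divisor, it becomes $\Q$-linearly equivalent to $\rho R(m/q+d+2)\cL$. Restricting to $\{x\}\times Y$ for very general $x$, we obtain
\[
\tfrac12\le(m/q+d+2)\,\tau=O(\tau/\beta).
\]
This is false for large $C$.
\end{proof}

\section{Construction of Abelian Varieties}\label{sec5}

\subsection{Primitive triples}

\begin{defn}
A bounded triple $(Y,U,N)$ is \emph{primitive} if $N$ is not big and every nonconstant rational function has an $N$-big polar divisor on $U$.
\end{defn}

Primitivity is preserved by enlargements with $N'$ not big, by Frobenius twists, and by the quotients of Lemma \ref{quot}.

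\begin{lem}\label{prim}
$(1)$ On a primitive triple, $\cO(U)=k$, and every bounded subbundle of a trivial bundle is constant.

$(2)$ Along any sequence of primitive triples of dimension $d$ with admissible divisors $L$ such that $L^d\to0$, we have $\tau(L)=O(\varepsilon(L))$.
\end{lem}

\begin{proof}
A bounded line bundle is not $N$-big, so any two of its sections are proportional. Applying this to $\cO_U$ and to the Pl\"ucker coordinates gives (1). Proposition \ref{gap} gives $L^d=O(\varepsilon(L)^d)$, and (2) follows from \eqref{sesh}.
\end{proof}

\begin{prop}\label{alb}
Fix $d$. Suppose that a commutative infinitesimal group scheme $Q$ of sufficiently large order acts freely on the open part of a primitive triple $W$ of dimension $d$. Then $W$ has a nonconstant rational map to an abelian variety.
\end{prop}

\begin{proof}
Take a sequence of counterexamples with $|Q|\to\infty$. Let $(Y,U,N)$ be the quotient of $W$ by $Q$. Let $Z$ be the normalization of $Y\times Y$ in the quotient of $W\times W$ by the diagonal action of $Q$.

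Because $Q$ is commutative, $\pi\colon Z\to Y\times Y$ is a $Q$-torsor over $U\times U$, and this torsor is trivial along the diagonal. The bundle $\pi^*\pi_*\cO_Z$ is trivial over $U\times U$, so $\det\pi_*\cO_Z$ is torsion there. Hence the two conditions in Proposition \ref{two} hold for a multiple $G$ of $\partial$.

Take $L=cN+\epsilon H$ with $H$ ample. For each member of the sequence we choose first $c$ large and then $\epsilon$ small, so that $L^d\to0$. Put $a=\varepsilon(L)$ and $\cL=\pi^*(L_1+L_2)$. By Lemma \ref{quot}, a model $Z'$ of $Z$ is a bounded triple whose nef line bundle is dominated, in the order $\preceq$, by a multiple of $N_1+N_2$. As $c$ is large, $Z'$ has an admissible divisor $L'$ with $\cL\preceq L'\preceq2\cL$. Lemma \ref{prim} and Proposition \ref{two} give
\[
\varepsilon(L')=O(a),\qquad\text{whereas}\qquad L'^{2d}\ge|Q|\,a^{2d}.
\]
So Proposition \ref{gap} yields a map $Z'\dashrightarrow B$ whose fibers $V$ satisfy $L'^r\cdot V=O(a^r)$.

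This map does not factor set-theoretically through either projection to $Y$. Indeed, the general fibers of these projections are birational to $W$, so they have degree $|Q|$ over the other factor. If $V$ were a union of such fibers, then $L'^r\cdot V\ge|Q|a^r$.

Therefore $k(B)$ contains a function which depends on both variables. After raising it to a power of $p$, we may regard it as a function on $Y\times Y$. Its polar divisor $\Theta$ on $U\times U$ is not $(N_1+N_2)$-big.

Let $\tilde Y\to Y$ be a smooth projective alteration. Extend the pull-back of $\Theta$ to a line bundle on $U\times\tilde Y$. It defines a morphism from $U$ to a translate of the abelian variety ${\rm Pic}^0(\tilde Y)_{\rm red}$. By assumption, this morphism is constant. So the line bundle is an exterior product, and pushing forward gives $\Theta\sim_\Q\Theta'_1+\Theta''_2$ on $U\times U$. Restricting to general slices, we see that $\Theta'$ and $\Theta''$ are $\Q$-linearly equivalent to polar divisors of nonconstant functions. Both are $N$-big, so $\Theta$ is $(N_1+N_2)$-big. This is a contradiction.
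\end{proof}

\subsection{Frames of Frobenius direct images}

From now on, $X$, $N_X$, and $\Sigma$ are as in Theorem \ref{main3}, and $H_X$ is ample on $X$. Let $\fC$ be the class of bounded triples $(Y,U,N)$ equipped with a morphism $\rho\colon Y\to X$ such that:
\begin{itemize}
\item $\rho(Y)\not\subset\Sigma$, and $N-\rho^*N_X$ is nef;
\item $N$ is not big, and $N+\rho^*H_X$ is big.
\end{itemize}
The class $\fC$ contains $(X,X,N_X)$. Let $\delta\ge1$ be the smallest defect of a member of $\fC$.

Consider a member of defect $\delta$. If an effective divisor on $U$ is not vertical, then the enlargement by it has smaller defect, by Lemma \ref{vert}. So this enlargement is big. Hence \emph{a member of defect $\delta$ is primitive if and only if no nonconstant function has a vertical polar divisor}.

\begin{lem}\label{cut}
Let $(Y,U,N)\in\fC$ have defect $\delta$. Then some locally closed subvariety of $U$ is the open part of a primitive member of $\fC$ of defect $\delta$.
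\end{lem}

\begin{proof}
Suppose that a nonconstant function $h$ has a vertical polar divisor $D$. Taking $p$-th roots, we may assume $dh\ne0$. Enlarge by $D$; the defect does not change. By Lemma \ref{abel}, we may then assume that $h$ is regular on $U$ and that $dh$ has no zeros there.

Let $Y'$ be the normalized closure of a component of a very general fiber of $h$. It is a bounded triple, and $N+\rho^*H_X$ is big on it. Put $\nu=\nu(N)$. As $Y'$ is vertical, $\nu(N|_{Y'})\le\nu-1$. Equality holds, because $N$ is big on a general complete intersection of dimension $\nu$, and hence on its intersection with the moving divisor $Y'$. So $Y'\in\fC$ has defect $\delta$. We conclude by induction on the dimension.
\end{proof}

\begin{prop}\label{frames}
Some primitive member of $\fC$ of defect $\delta$ has a nonconstant rational map to an abelian variety.
\end{prop}

\begin{proof}
Fix $(Y,U,N)\in\fC$ of defect $\delta$. For $q=p^e$, the bundle $E=F^e_*\cO_U$ is bounded, since $F^{e*}E$ is filtered by truncated symmetric powers of $\Omega_U$. Let $r=\rk E$, and let $P\to U$ be the principal ${\rm GL}_r$-bundle of frames of $E$.

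We claim that $P$ is the open part of a member of $\fC$ of defect $\delta$. Let $\bar E$ extend a Frobenius pull-back of $E$, as in the definition of boundedness. Then $P$ is finite over the frame bundle of $\bar E|_U$, which is open in $\mathbb{P}(\cG)$ for $\cG=(\bar E^*)^{\oplus r}\oplus\cO$. Normalize $\mathbb{P}(\cG)$ in $P$, and put $N_P=\cO(1)+cN$ with $c\gg0$.

The boundary consists of $\partial$, the hyperplane at infinity, and the determinant hypersurface, so we obtain a triple. It is bounded because $\Omega_{P/U}$ is trivial. Since $\cG^*\langle cN\rangle$ is nef, $N_P$ is big over a subvariety of $Y$ exactly when $N$ is big on that subvariety. Hence $\nu(N_P)=\nu(N)+r^2$, and the claim follows.

Let $W\subset P$ be the open part of a primitive member given by Lemma \ref{cut}. Let $G_j$ be the $j$-th Frobenius kernel of ${\rm GL}_r$. Consider the closed subscheme
\[
\{(w,\gamma):w\gamma\in W\}\subset W\times G_j .
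\]
For $l\gg0$, its ideal is the image of $\ker(\cP^l_P|_W\to\cP^l_W)$ in the trivial bundle $\cO_W\otimes\cO(G_j)$. By Lemmas \ref{abel} and \ref{prim}, this ideal is constant after a refinement. So the subscheme is $W\times\bH_j$, where $\bH_j\subset G_j$ is the stabilizer of $W$. The group scheme $\bH_j$ acts freely on $W$. Its order is the length of the $j$-th Frobenius neighborhood of a general point in its fiber of $W\to U$.

If $\dim W>\dim Y$ for some $e$, then the fibers of $W\to U$ have positive dimension, and $|\bH_j|\to\infty$ for this fixed $W$.

Otherwise $\dim W\le\dim Y$ for all $e$. The pull-back of the algebra $E$ to $W$ is a free module, and its structure constants lie in $\cO(W)=k$. So it admits an algebra homomorphism to $\cO_W$. This means that $W\to U$ factors through $F^e$. Thus the fibers contain the $e$-th Frobenius neighborhoods of their points in $W$, and $|\bH_e|\ge p^e$.

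In both cases we have primitive members of bounded dimension with free actions of infinitesimal group schemes of unbounded order. Freeness bounds the dimensions of the Lie algebras. By Lemma \ref{group}, these group schemes have commutative subquotients $Q=\bH'/\bH''$ of unbounded order. We apply Proposition \ref{alb} to the action of $Q$ on $W/\bH''$.
\end{proof}

\subsection{Proof of Theorem \ref{main3}}

Let $(Y,U,N)$ be given by Proposition \ref{frames}. Put $d=\dim Y$ and $\nu=\nu(N)=d-\delta$. After modifying $Y$, we have a morphism $\alpha\colon Y\to A$ to an abelian variety of dimension $s>0$, whose image contains $0$ and generates $A$. Let $H$ be symmetric and very ample on $A$, and let $H_Y$ be ample on $Y$ with $H_Y-2\alpha^*H$ nef. By primitivity, $N+\alpha^*H$ is big. Below, $\ell$ is a large integer prime to $p$.

\smallskip
\emph{Step 1: put $\Theta=(\alpha_1-\alpha_2)^*H$. Then $M=N_1+N_2+\Theta$ is not big on $Y\times Y$.}

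Suppose that $M$ is big. Then there is $\eta\in(0,1]$ such that $M\cdot C\ge\eta\mult_zC$ for all curves $C$ through a general point $z$ of any \'etale cover of $Y\times Y$.

Pull back $[\ell]\colon A\to A$ by $\alpha_1-\alpha_2$, and let $Z_\ell$ be a connected component. Proposition \ref{two} applies to $Z_\ell$ with $G=0$. Take $L=cN+\epsilon H_Y$, with $c$ fixed and large, and take $\ell^2\ge1/\epsilon$. Let $\beta\colon Z_\ell\to A$ be the lift of $\alpha_1-\alpha_2$. Then $L_1+L_2-N_1-N_2-\beta^*H$ is nef on $Z_\ell$.

If a curve $C\ni z$ is not contracted by $\beta$, then $\beta^*H\cdot C\ge\mult_zC$. If it is contracted, then $(N_1+N_2)\cdot C=M\cdot C\ge\eta\mult_zC$. So the Seshadri constant of $L_1+L_2$ on $Z_\ell$ is at least $\eta$. But $\tau(L)\to0$ as $\epsilon\to0$, by Lemma \ref{prim}. This contradicts Proposition \ref{two}.

\smallskip
\emph{Step 2: $\alpha$ is surjective and $s=\delta$.}

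Map $Y\times Y$ to $X$ through the first factor. The class $M+\rho_1^*H_X$ is big. Indeed, a multiple of it dominates $\alpha_1^*H$, hence also $\alpha_2^*H$, and both $N+\rho^*H_X$ and $N+\alpha^*H$ are big. By Step 1, $(Y\times Y,U\times U,M)$ therefore belongs to $\fC$. Its defect is at least $\delta$, so
\begin{equation}\label{zero}
\Theta^{\delta+1}\cdot N_1^\nu\cdot N_2^\nu\equiv0 .
\end{equation}

On $A\times Y$, let $\Theta'$ be the pull-back of $H$ by $(z,y)\mapsto z-\alpha(y)$. Then $D={\rm pr}_{1*}(\Theta'^{\delta+1}\cdot N_2^\nu)$ is a nef divisor class on $A$. By \eqref{zero}, we have $\alpha^*D\cdot N^\nu\equiv0$. A nonzero nef class on $A$ is numerically the pull-back of an ample class from a nonzero quotient, so its pull-back to $Y$ is $N$-big by primitivity. Hence $D\equiv0$.

Since $N+\alpha^*H$ is big, we have $\alpha^*H^\delta\cdot N^\nu>0$. In particular $\delta\le\dim\alpha(Y)\le s$. Consider the numbers
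\[
e_j=\Theta'^j\cdot H_1^{s+\delta-j}\cdot N_2^\nu .
\]
We have $e_\delta=H^s\,(\alpha^*H^\delta\cdot N^\nu)>0$. The involution $(z,y)\mapsto(\alpha(y)-z,y)$ exchanges $\Theta'$ and $H_1$, so $e_s=e_\delta$. If $\delta<s$, then the Khovanskii--Teissier inequalities give $e_{\delta+1}>0$. But $e_{\delta+1}=D\cdot H^{s-1}=0$. Thus $\delta=\dim\alpha(Y)=s$.

\smallskip
\emph{Step 3: there are a numerically flat bundle $E$ on $A$ and a generically injective rational map $Y\dashrightarrow\mathbb{P}(E)$ over $A$.}

Let $\alpha_\ell\colon Y_\ell\to A$ be the base change of $\alpha$ by $[\ell]$, and put $M_\ell=N+\alpha_\ell^*H$. Let $U_0\subset U$ be the complement of the augmented base locus of $N+\alpha^*H$. We distinguish curves contracted by $\alpha_\ell$ from the others, as in Step 1. This shows that the Seshadri constants of $M_\ell$ at all points over $U_0$ have a positive lower bound independent of $\ell$.

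Hence there is an integer $c$, independent of $\ell$, with the following property. For any two points $x\ne y$ over $U_0$ and for $q\gg0$, the sections of $\omega_{Y_\ell}(qcM_\ell)$ surject onto the quotient modulo $\fm_x^{[q]}\fm_y^{[q]}$. The Frobenius trace is surjective on the smooth locus. As in \cite{MuS}, it follows that the sections of $\omega_{Y_\ell}(cM_\ell)$ separate $x$ and $y$.

We may assume that $K_U$ extends to a line bundle $\bar K$ on $Y$ which contains $\omega_Y$. Put $\cF=\alpha_*\cO(\bar K+cN)$. The sections above are maps $H^{-c}\to[\ell]^*\cF$. The sum of their images and of all their $A[\ell]$-translates has the form $[\ell]^*\cV$ for a subsheaf $\cV\subset\cF$. This subsheaf defines a generically injective map $Y\dashrightarrow\mathbb{P}(\cV)$. Moreover, $\cV\langle cH/\ell^2\rangle$ is nef, since $[\ell]^*\cV$ is a quotient of a sum of line bundles numerically equivalent to $-cH$.

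We claim that $\mu_{\max}(\cF)\le0$ with respect to $H$. The maximal destabilizing subsheaf of $\cF$ is strongly semistable, as $A$ is an abelian variety \cite{MR}. So it remains semistable on generically finite covers of $A$. Take for such a cover a general complete intersection of $\nu$ members of a multiple of $N+\epsilon H_Y$. There the subsheaf has a nonzero map to $\bar K+cN$. We obtain
\[
\frac{\mu_{\max}(\cF)}{H^s}\le
\frac{(\bar K+cN)\cdot(N+\epsilon H_Y)^\nu\cdot\alpha^*H^{s-1}}{(N+\epsilon H_Y)^\nu\cdot\alpha^*H^s}.
\]
Since $K_U$ is bounded, the right-hand side tends to $0$ with $\epsilon$. This proves the claim.

The sheaf $\cF$ does not depend on $\ell$, and Chern numbers are integers. For large $\ell$, the nefness of $\cV\langle cH/\ell^2\rangle$ therefore forces $c_1(\cV)\cdot H^{s-1}=0$. So $E=\cV^{**}$ is strongly semistable.

If $s\ge2$, restrict to a general complete intersection surface, on which $E\langle cH/\ell^2\rangle$ is nef. The classes $c_1^2$ and $c_1^2-c_2$ of a nef twisted bundle are nonnegative. Hence the integers
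\[
c_1(E)^2\cdot H^{s-2}\quad\text{and}\quad\bigl(c_1(E)^2-c_2(E)\bigr)\cdot H^{s-2}
\]
are at least $-O(\ell^{-4})$, and so they are nonnegative. By the Hodge index theorem and Bogomolov's inequality, both vanish.

A strongly semistable reflexive sheaf with ${\rm ch}_1\cdot H^{s-1}={\rm ch}_2\cdot H^{s-2}=0$ is a numerically flat bundle \cite[Theorem 4.1 and Proposition 5.1]{Lan1}. This completes Step 3.

\smallskip
\emph{Step 4: $Y$ is dominated by a semi-abelian variety.}

A numerically flat bundle on $A$ is an iterated extension of line bundles in ${\rm Pic}^0(A)$ \cite{MN,Lan2}. There are no nontrivial extensions between distinct such line bundles, and $[p]^*$ kills $H^1(A,\cO_A)$. Hence $[p^m]^*E=\bigoplus P_j$ with $P_j\in{\rm Pic}^0(A)$, for $m\gg0$.

Let $Y'$ be a reduced component of the base change of $Y$ by $[p^m]$. It maps generically injectively to $\mathbb{P}(\bigoplus P_j)$. Discard the coordinates which vanish identically on $Y'$. The locus where the remaining coordinates are nonzero is a semi-abelian variety $G$ over $A$. Let $S\subset G$ be the closure of the image of $Y'$.

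The variety $Y'$ is dominated by a Frobenius twist $\tilde Y$ of a Galois \'etale cover of $Y$. With the pulled-back data, $\tilde Y$ is a member of $\fC$ of defect $\delta$. It is primitive: the symmetric functions in the conjugates of a function with vertical poles have vertical poles, so they are constant.

The coordinates of $\tilde Y\dashrightarrow G$ are rational sections of $\bar K+cN-P_j$. Their poles lie over a subset of codimension two in $A$. By Lemma \ref{vert}, applied with the class $\alpha^*H$, these poles are vertical, and then so are the zeros. After an enlargement, we thus have a morphism $\psi\colon\tilde U\to G$ from the open part of a primitive triple.

Translations trivialize $\psi^*\cP^j_G$. By Lemmas \ref{abel} and \ref{prim}, for every $j$ the kernel of $\psi^*\cP^j_G\to\cP^j_{\tilde U}$ is constant on a dense open set. For very general $y$, these kernels determine the ideal of $\psi(y)^{-1}S$ at the identity. So $\psi(y)^{-1}S$ does not depend on $y$, and $S$ is a coset of a semi-abelian subvariety of $G$.

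The map $Y'\dashrightarrow S$ is purely inseparable. Hence a Frobenius twist $G'$ of this semi-abelian subvariety has a dominant, generically finite rational map to $Y$. Its composite with $\alpha$ is, up to translation, a surjective homomorphism which induces an isogeny from the abelian quotient $A'$ of $G'$ to $A$.

\smallskip
\emph{Step 5: conclusion.}

As $X$ has no rational curves, the composite $G'\dashrightarrow Y\to X$ factors through a morphism $v\colon A'\to X$. Its image is $\rho(Y)$, which is not contained in $\Sigma$. It is nonconstant, because $N+\rho^*H_X$ is big and $N$ is not.

Finally, $N-\rho^*N_X$ is nef, so $\rho^*N_X\cdot N^\nu\cdot\alpha^*H^{s-1}=0$. The class $N^\nu$ has positive degree on the general fiber of $\alpha$. By the projection formula on a common model of $G'$ and $Y$, the nef class $v^*N_X$ has degree zero with respect to the ample pull-back of $H$ to $A'$. Therefore $v^*N_X\equiv0$.\qed

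\section{Appendix}

\subsection{Commutative subquotients of infinitesimal group schemes}

The proof of the following lemma is modeled on Dieudonn\'e's structure theory of formal groups \cite{Die}.

\begin{lem}\label{group}
Let $\bH_1,\bH_2,\dots$ be finite infinitesimal group schemes over $k$ whose Lie algebras have bounded dimension and whose orders tend to infinity. Then they have commutative subquotients of unbounded order.
\end{lem}

\begin{proof}
The heights of the $\bH_i$ tend to infinity. For fixed $j$, their $j$-th Frobenius kernels have bounded order. Take the ultraproduct of these kernels, for a nonprincipal ultrafilter on the indices $i$. As $j$ varies, we obtain the Frobenius kernels of an infinite connected formal group $\cG$ over an ultrapower of $k$. The ring of $\cG$ is noetherian.

The existence of a commutative subquotient of given order is a first-order condition on a finite Hopf algebra of given dimension. So it is enough to find an infinite commutative subquotient of $\cG$. We may assume that $\cG$ is reduced.

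Consider the conjugation actions of $\cG$ on the finite-dimensional spaces $\cO(\cG)/\fm^l$. Their kernels decrease, and by noetherianity they stabilize at the center. If the center is infinite, we are done. Otherwise we divide by it, and we may assume that $\cG$ is Zariski dense in a smooth connected linear algebraic group $G$.

If $G$ is solvable, its derived series gives the required subquotient. If not, we pass to the images in the semisimple quotient, and we may assume that $G$ is semisimple and nontrivial.

Let $G_j$ be the $j$-th Frobenius kernel of $G$, and put $\cG_j=\cG\cap G_j$. The formal group $\cG$ normalizes $\cG_j$, and it acts trivially on $G_j/\cG_j$ by conjugation. By density, the same two statements hold for $G$. Hence $[G,G_j]\subset\cG_j$. On a root subgroup $\mathbb{G}_a\subset G$, the commutator with a general element of the maximal torus is an automorphism. So $\cG$ contains all Frobenius kernels of this $\mathbb{G}_a$.
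\end{proof}

\subsection{Related open problems}

Over $\mathbb{C}$, the Iitaka fibration of a projective manifold with nef cotangent bundle becomes smooth on a finite \'etale cover \cite{Hor}. Theorem \ref{main2} describes only the reduced fibers. Our argument does not exclude multiple fibers along which a family of unramified maps from abelian varieties becomes inseparable.

\begin{prob}
Which multiple fibers can occur in Theorem \ref{main2}, and when can they be removed by a finite \'etale cover?
\end{prob}

Nefness of $\Omega_X$ enters our proof through the boundedness of the jet bundles. The absence of rational curves alone does not give this bound.

\begin{prob}
Is $K_X$ semi-ample for every smooth projective variety $X$ in characteristic $p$ which contains no rational curve?
\end{prob}

\end{document}
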